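\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}[thm]{Example}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\Tlog{\mathbb{T}_{\log}}
\newcommand\Tsc{T^{\mathrm{sc}}}
\newcommand\Tdf{T^{\mathrm{df}}}
\newcommand\Lsc{\mathcal{L}^{\mathrm{sc}}}
\newcommand\cO{\mathcal{O}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fu{\mathfrak{u}}
\DeclareMathOperator\LD{LD}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\tp{tp}

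\title{Model Completeness for the Field of Logarithmic Transseries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the conjecture that the ordered valued differential field $\mathbb{T}_{\log}$ of logarithmic transseries is model complete. We axiomatize its theory and show that this theory is decidable and has NIP. The structure induced on the constant field and the value group is exactly the asymptotic couple with its scalar multiplication, for which we prove quantifier elimination. In particular, the discrete set $\Psi$ is stably embedded in the field itself, as a pure ordered set.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\medskip\noindent
Gehret~\cite{Geh} proved quantifier elimination for the asymptotic couple of the field $\Tlog$ of logarithmic transseries, as evidence for the conjecture that the field itself is tame. Here we prove that conjecture. We also show that the field adds just one thing to its asymptotic couple, namely multiplication by constants.

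\medskip\noindent
The letters $m,n$ always denote natural numbers. Let $\ell_0,\ell_1,\ldots$ stand for $x,\log x,\ldots$, and put $f^\dagger:=f'/f$. Then
\[
\Tlog\ =\ \bigcup_n\R[[\ell_0^{\R}\cdots\ell_n^{\R}]]
\]
is an increasing union of ordered Hahn fields, with the termwise derivation $\partial$ given by $\ell_n^\dagger=(\ell_0\cdots\ell_n)^{-1}$. Its valuation $v$ has as value group a lexicographic sum $\Gamma_{\log}$ of copies of $\R$, and we write $f\preceq g$ for $vf\geq vg$. The derivation induces the map $\psi(vf):=v(f^\dagger)$ on the nonzero elements of $\Gamma_{\log}$. The image $\Psi$ of $\psi$ has order type $\omega$, and $(\Gamma_{\log},\psi)$ is the \textbf{asymptotic couple} of $\Tlog$. The constants act on $\Gamma_{\log}$ in a definable way: $c\cdot vf=vg$ whenever $g^\dagger=cf^\dagger$.

\begin{thm}\label{mainA}
In the language $\{0,1,+,-,\cdot,\partial,\leq,\preceq\}$, the theory of $\Tlog$ is model complete and decidable, and it has NIP.
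\end{thm}

\begin{thm}\label{mainB}
Let $K\equiv\Tlog$ have constant field $C$ and value group $\Gamma$.
\begin{enumerate}
\item The two-sorted structure $(C,\Gamma)$ has quantifier elimination in the language $\Lsc$ of Section~\ref{scalars}.
\item Every subset of $C^m\times\Gamma^n$ definable in $K$ is definable in $(C,\Gamma)$.
\item Every subset of $C^m\times\Psi^n$ definable in $K$ is a finite union of sets $X\times Y$, with $X$ semialgebraic and $Y$ definable in $(\Psi;<)$.
\end{enumerate}
\end{thm}

\medskip\noindent
The one-sorted couple $(\Gamma_{\log},\psi)$ is well understood. It has quantifier elimination and $\Psi$ is stably embedded in it~\cite{Geh}; it has NIP~\cite{GehNIP}, is distal~\cite{GK}, and is d-minimal~\cite{GKP}. Model completeness of the field is the goal of Gehret's thesis~\cite{GehThesis}, which sets out a strategy centered on the group of logarithmic derivatives. Tameness of the field, and even the semialgebraicity of the structure induced on $\R$, are still recorded as conjectures in~\cite{GKP}. For the larger field $\T$ of logarithmic-exponential transseries, the analogue of Theorem~\ref{mainA} is due to Aschenbrenner, van den Dries and van der Hoeven~\cite{ADH}, and we rely on their theory of $\omega$-free and newtonian fields. The analogue of Theorem~\ref{mainB}(2) is false for $\T$, by~\cite{ADH22}.

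\medskip\noindent
The difficulty is that not every element of $\Tlog$ is a logarithmic derivative. An extension of a model can contain new logarithmic derivatives resembling infinite sums $\sum t_n\ell_n^\dagger$, and we must control all differential-algebraic relations among them. Two ideas do this. First, any such relation gives rise to a \emph{linear} one (Lemma~\ref{linearization}). Second, unexpected linear relations are excluded by a first-order property that we call \emph{rigidity}. Rigidity is reminiscent of the optimal approximation property for images of additive polynomials~\cite{DK}. It holds in $\Tlog$ because the derivatives of $\sum\ell_n^\dagger$ are quasi-symmetric in the $\ell_n^\dagger$.

\subsection{Conventions}
We follow~\cite{ADH}. An \textbf{$H$-field} is an ordered differential field $F$, with constant field $C_F$, such that $f>C_F\Rightarrow f'>0$ and the convex hull $\cO$ of $C_F$ equals $C_F+\fm$, where $\fm$ is the maximal ideal of $\cO$. Its value group is $\Gamma_F$, we put $\psi(0):=\infty$, and $\Psi_F:=\psi(\Gamma_F\setminus\{0\})$. A superscript $<$ selects the negative elements of a set. The relations $\prec$ and $\asymp$ are derived from $\preceq$, and $f\sim g$ means $f-g\prec g$. For $f\not\asymp1$ we have $f\succ1\Leftrightarrow f^\dagger>0$. We put $F^\dagger:=\{f^\dagger:f\in F^\times\}$. Embeddings of $H$-fields preserve $\partial$, $\leq$ and $\preceq$. ``Definable'' allows parameters.

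\section{Asymptotic Couples with Scalars}\label{scalars}

\noindent
In a divisible $H$-asymptotic couple with asymptotic integration, each $\alpha$ equals $\beta+\psi(\beta)$ for a unique $\beta\neq0$, and $s\alpha:=\psi(\beta)$. As in~\cite{Geh}, let $T_0$ be the theory of those couples of this kind in which $\min\Psi=s0>0$ and $s$ restricts to a bijection $\Psi\to\Psi^{>s0}$ sending each element to its immediate successor. The inverse of this bijection is $p$, with default value $\infty$.

\begin{fact}[{\cite[3.4, 3.7, 5.1, 5.3]{Geh}}]\label{gehret}
Let $(\Gamma,\psi)\models T_0$ and $\alpha,\beta\in\Gamma$.
\begin{enumerate}
\item $\psi(\alpha-\beta)=\beta$ iff $\beta=s\alpha$.
\item If $s\alpha<s\beta$, then $\psi(\beta-\alpha)=s\alpha$.
\item Divisible subgroups closed under $\psi,s,p$ are models of $T_0$. Embeddings between models of $T_0$ commute with $s$ and $p$.
\end{enumerate}
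\end{fact}

\noindent
We write $\alpha\approx\beta$ if $\psi(\alpha-\beta)>\psi(\beta)$. In that case $\alpha$ and $\beta$ are nonzero, with the same sign and the same $\psi$-value. The following way of adding scalars is taken from~\cite{AD}.

\begin{definition}
A \textbf{scalar couple} $(C,\Gamma)$ consists of an ordered field $C$ and an ordered $C$-vector space $\Gamma$ with a map $\psi$, such that $(\Gamma,\psi)\models T_0$ and, for nonzero $\alpha,\beta\in\Gamma$:
\begin{itemize}
\item[(S1)] $\psi(c\alpha)=\psi(\alpha)$ for all $c\in C^\times$;
\item[(S2)] if $\psi(\alpha)=\psi(\beta)$, then $\alpha\approx c\beta$ for some $c\in C$.
\end{itemize}
The language $\Lsc$ has the symbols of ordered fields (with inverse) on $C$, the symbols $0,+,-,<,\psi,s,p,\infty$ on $\Gamma\cup\{\infty\}$, scalar multiplication, and a function sending $(\alpha,\beta)$ to the unique $c$ in (S2), or to $0$ if (S2) does not apply. The $\Lsc$-theory of scalar couples with $C$ real closed is $\Tsc$.
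\end{definition}

\noindent
By Fact~\ref{gehret}(3), substructures of scalar couples are scalar couples. Moreover, a semilinear map over an embedding of ordered fields is an $\Lsc$-embedding as soon as it preserves signs and commutes with $\psi$.

\begin{thm}[Quantifier Elimination for $\Tsc$]\label{qe}
Let $(C_0,\Gamma_0)\subseteq(C,\Gamma)$ be scalar couples, and let $j$ embed $(C_0,\Gamma_0)$ into a $|\Gamma|^+$-saturated model $(C^*,\Gamma^*)$ of $\Tsc$. Then $j$ extends to an embedding of $(C,\Gamma)$. On $C$ and $\Psi$ we may prescribe the extension to be any embeddings $C\to C^*$ and $(\Psi;<,s)\to(\Psi^*;<,s)$ that agree with $j$ on $C_0$ and $\Psi_0$.
\end{thm}
\begin{proof}
Such embeddings of $C$ and $\Psi$ exist, by saturation and quantifier elimination for real closed fields and for $\N$ with order, zero and successor. Fix them and call them $j$. Note that for $\beta\in\Psi$ we have $\beta\in\Gamma_0\Leftrightarrow\beta\in\Psi_0\Leftrightarrow s\beta\in\Psi_0$.

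\textbf{Step 1: adding $\Psi$.} Let $\Gamma_1$ be the $C_0$-span of $\Gamma_0\cup\Psi$. Consider $\xi=\alpha+\sum_{k=1}^nc_k\beta_k$, where $n\geq1$, $\alpha\in\Gamma_0$, $c_k\in C_0^\times$, and $\beta_1<\cdots<\beta_n$ are in $\Psi\setminus\Psi_0$. Put $c:=\sum c_k$. If $c=0$, let $\eta:=\alpha$. Otherwise let $\sigma:=s(-\alpha/c)\in\Psi_0$ and $\eta:=\alpha+c\sigma$, so $\psi(\eta)=\sigma$. In both cases
\[
\xi-\eta\ =\ \sum_kd_k\tau_k,\qquad\tau_1<\tau_2<\cdots\text{ in }\Psi,\quad d_k\in C_0^\times,\quad\sum_kd_k=0,
\]
where $\tau_1=\beta_1$ or $\tau_1=\sigma$. Thus $s\tau_1\neq\psi(\eta)$. Since $\xi-\eta=\sum_kd_k(\tau_k-s\tau_1)$, Fact~\ref{gehret} gives $\xi-\eta\approx d_1(\tau_1-s\tau_1)$, which has $\psi$-value $s\tau_1$. Hence
\[
\xi\approx\eta\ \text{ if }\psi(\eta)<s\tau_1,\qquad\xi\approx d_1(\tau_1-s\tau_1)\ \text{ otherwise.}
\]
In particular $\xi\neq0$. The same computation applies to $j\alpha+\sum j(c_k)j(\beta_k)$. So $j$ extends to a semilinear map on $\Gamma_1$ that preserves signs and commutes with $\psi$. The display also shows that $(C_0,\Gamma_1)$ satisfies (S2).

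\textbf{Step 2: adding scalars.} By (S2), each finite-dimensional $C_0$-subspace of $\Gamma_1$ has a basis $\alpha_1,\ldots,\alpha_n$ with $\psi(\alpha_1)<\cdots<\psi(\alpha_n)$. A nontrivial $C$-linear combination of the $\alpha_k$ is $\approx$ its first nonzero term, and likewise in $\Gamma^*$. So $j$ extends to the $C$-span of $\Gamma_1$.

\textbf{Step 3: immediate extensions.} Suppose $j$ is defined on a $C$-subspace $\Gamma_2\supseteq\Psi$, and let $\alpha\in\Gamma\setminus\Gamma_2$. By saturation there is $\alpha^*\in\Gamma^*$ with
\begin{equation}\label{balls}
\psi(\alpha^*-j\beta)\ \geq\ j\psi(\alpha-\beta)\quad\text{for all }\beta\in\Gamma_2.
\end{equation}
Every element of $\Psi$ is a $\psi$-value of $\Gamma_2$. So for $\beta\in\Gamma_2$, (S2) gives $\beta_1\in\Gamma_2$ with $\alpha-\beta\approx\beta_1$, and then $\alpha^*-j\beta\approx j\beta_1$ by~\eqref{balls} for $\beta+\beta_1$. Thus $\alpha\mapsto\alpha^*$ extends $j$ to $\Gamma_2+C\alpha$. Zorn's lemma finishes the proof.
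\end{proof}

\begin{cor}\label{scstable}
$\Tsc$ has quantifier elimination. In its models, each definable subset of $C^m\times\Psi^n$ is a finite union of sets $X\times Y$ with $X$ semialgebraic and $Y$ definable in $(\Psi;<)$.
\end{cor}
\begin{proof}
The first claim is the usual embedding test. By the last sentence of Theorem~\ref{qe}, the type over a model of a tuple from $C^m\times\Psi^n$ is determined by the types of its two parts in the ordered field and in the ordered set. Now use compactness.
\end{proof}

\section{Admissible $H$-Fields}

\noindent
For an $H$-field $F$ whose asymptotic couple has no gap, put $I(F):=\{a\in F:va>\Psi_F\}$. A nonzero $a$ lies in $I(F)$ iff $va=\alpha+\psi(\alpha)$ for some $\alpha>0$; see~\cite[2.4]{Geh}. Hence $I(F)=F\cap I(F_1)$ for any such extension $F_1$ of $F$. Also $f\asymp1$ iff $f^\dagger\in I(F)$.

\medskip\noindent
The properties ``$\omega$-free'' and ``newtonian'' have computable axiomatizations, and they are preserved when $\partial$ is replaced by $\gamma^{-1}\partial$ with $\gamma>0$. Beyond this we only need the following results; the numbers refer to~\cite{ADH}.

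\begin{fact}\label{adh}
Let $F$ be an $H$-field.
\begin{enumerate}
\item If $F$ is $\omega$-free, then $\Psi_F$ has no largest element, and the following are $\omega$-free: every differentially algebraic $H$-field extension of $F$, and every $H$-subfield whose $\Psi$-set is cofinal in $\Psi_F$ (11.7.20, 13.6.1).
\item If $F$ is $\omega$-free and real closed, then $F$ has a \emph{newtonization}: an immediate, differentially algebraic, real closed, newtonian $H$-field extension that embeds over $F$ into every $\omega$-free newtonian $H$-field extension of $F$ (10.5.8, 14.5.4).
\item If $F$ is $\omega$-free and newtonian, then $\partial F=F$ and $I(F)=(1+\fm)^\dagger$ (14.2.2, 14.2.5).
\item Let $F$ be $\omega$-free, real closed and newtonian. If $f,f^*$ in $H$-field extensions are pseudolimits of the same divergent pc-sequence in $F$, then $f\mapsto f^*$ gives an isomorphism $F\langle f\rangle\to F\langle f^*\rangle$ over $F$ (10.5.8, 11.4.7, 11.4.8, 11.4.13, 14.0.2).
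\item Let $y_0\in F$, $y_0\succ1$, with $v(y_0^\dagger)=\max\Psi_F$, and let $y_1,y_2,\ldots$ in an $H$-field extension satisfy $y_{n+1}'=y_n^\dagger$. Then $F_\omega:=F(y_1,y_2,\ldots)$ is an $\omega$-free $H$-field with constant field $C_F$ and value group $\Gamma_F+\sum_n\Z vy_n$, and the $v(y_n^\dagger)$ are cofinal in its $\Psi$-set. It embeds over $F$ into every $H$-field extension with surjective derivation (10.2.3, 11.7.17).
\item Let $F$ be $\omega$-free, and let $y>0$ in an $H$-field extension satisfy $\Gamma_F^<<vy<0$. Then $F\langle y\rangle$ is an $H$-field with constant field $C_F$ and value group $\Gamma_F\oplus\Z vy\oplus\Z v(y^\dagger)$. For any other such $y^*$, the map $y\mapsto y^*$ gives an isomorphism $F\langle y\rangle\to F\langle y^*\rangle$ over $F$ (Section 13.4 and 13.6.7).
\item $\Tlog$ is a real closed, $\omega$-free, newtonian $H$-field (11.7.15, 15.0.1, Appendix A).
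\end{enumerate}
\end{fact}

\begin{definition}
An $H$-field $E$ is \textbf{admissible} if it is $\omega$-free, $(\Gamma_E,\psi)\models T_0$, and $\LD(E):=E^\dagger+I(E)$ is a $C_E$-linear subspace of $E$.
\end{definition}

\noindent
For admissible $E$, define $\nu:\LD(E)\to\Gamma_E$ by $\nu(f^\dagger+\epsilon):=vf$ for $\epsilon\in I(E)$. This is a surjective group morphism with kernel $I(E)$, and we make $\Gamma_E$ a $C_E$-vector space by requiring $\nu$ to be linear. For $z\in\LD(E)\setminus I(E)$ we have
\begin{equation}\label{nu}
vz=\psi(\nu z),\qquad\nu z<0\ \Longleftrightarrow\ z>0.
\end{equation}
It follows that $(C_E,\Gamma_E)$ is a scalar couple. Embeddings of admissible $H$-fields induce embeddings of their scalar couples. If $E$ is also newtonian, then $\LD(E)=E^\dagger$.

\begin{example}\label{ex}
Let $E_0:=\Q(\ell_n^q:n\in\N,\ q\in\Q)$. For $E=\Tlog$ and for $E=E_0$ we have $\LD(E)=\sum_nC_E\ell_n^\dagger+I(E)$, and the asymptotic couple is a model of $T_0$ by~\cite{Geh}. So both fields are admissible.
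\end{example}

\begin{definition}
An $H$-field $F$ is \textbf{normalized} if $0\in\Psi_F$ and, for each $\beta\in\Psi_F^<$, the element $\beta^+:=\psi(\beta)$ is the immediate successor of $\beta$ in $\Psi_F$.
\end{definition}

\noindent
Replacing $\partial$ by $\gamma^{-1}\partial$ divides logarithmic derivatives by $\gamma$ and subtracts $v\gamma$ from $\psi$. If $E$ is admissible, $\gamma>0$ and $v\gamma\in\Psi_E$, then the result is normalized, by Fact~\ref{gehret}(2). We still write $\nu$ for the linear map with $\nu(f^\dagger)=vf$, and~\eqref{nu} remains true.

\medskip\noindent
For admissible $E$, take $y$ as in Fact~\ref{adh}(6) and put $\gamma:=\partial y/y$. Let $\widehat E$ be the $H$-field $E\langle y\rangle$ with the derivation $\delta:=\gamma^{-1}\partial$. In $\widehat E$ the symbols $\dagger$ and $\psi$ refer to $\delta$, so $y^\dagger=1$. We define the $C_E$-subspace
\[
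V_E\ :=\ \gamma^{-1}\LD(E)+C_E\gamma^\dagger+C_E\ \subseteq\ \widehat E.
\]

\begin{lemma}\label{hat}
The $H$-field $\widehat E$ is normalized, with $\Psi_{\widehat E}=(\Psi_E-v\gamma)\cup\{0\}$ and $\max\Psi_{\widehat E}=0$. Moreover, $\widehat E^\dagger\subseteq V_E+\fm$ and $v(V_E\setminus\fm)=\Psi_{\widehat E}$.
\end{lemma}
\begin{proof}
We may take $y$ in an elementary extension of $E$. Computing first with $\partial$, we have $\psi(vy)=v\gamma>\Psi_E$. So $\psi(v\gamma-\alpha)=s\alpha\in\Psi_E$ for all $\alpha\in\Gamma_E$, by Fact~\ref{gehret}(2). As $\Gamma_E$ is divisible, the $\Psi$-set of $E\langle y\rangle$ is $\Psi_E\cup\{v\gamma\}$, and the first sentence follows.

Each element of $\widehat E^\times$ has the form $ay^k\gamma^l(1+\epsilon)$ with $a\in E^\times$ and $\epsilon\prec1$. Hence $\widehat E^\dagger\subseteq V_E+\fm$, and so $\Psi_{\widehat E}\subseteq v(V_E\setminus\fm)$. Conversely, $\gamma^{-1}I(E)\subseteq\fm$, so each $z\in V_E$ is congruent modulo $\cO$ to $cg^\dagger$ or to $c(g\gamma)^\dagger$, with $c\in C_E$ and $g\in E^\times$. Thus $vz\in\Psi_{\widehat E}$ if $z\succeq1$.
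\end{proof}

\section{Rigidity}

\noindent
\emph{In this section $F$ is a normalized $H$-field with derivation $\delta$, and $V$ is a $C_F$-subspace of $F$ such that $vz\in\Psi_F$ for all $z\in V$ with $z\succ1$.} For $\mu\in\Psi_F^<$ put
\[
\cO_\mu\ :=\ \{f:\ f\preceq1\text{ or }\psi(vf)>\mu\}.
\]
This is a convex valuation ring containing $\cO$, and it shrinks as $\mu$ grows. Its maximal ideal is $\fm_\mu$. As $F$ is normalized,
\begin{equation}\label{level}
f\in\cO_\mu\ \Longleftrightarrow\ vf\geq\mu\qquad\text{whenever $vf\in\Psi_F$ or $f\in V$.}
\end{equation}
So $f^\dagger\in\cO_\mu$ for $f\in\cO_\mu\setminus\cO$. Since also $\delta\cO\subseteq\cO$, we get $\delta\cO_\mu\subseteq\cO_\mu$.

\medskip\noindent
A \textbf{cut} of $F$ is a nonempty downward closed subset $B$ of $\Psi_F^<$ without largest element. The ring $\cO_B:=\bigcap_{\mu\in B}\cO_\mu$ has maximal ideal $\fm_B:=\bigcup_{\mu\in B}\fm_\mu$. By~\eqref{level}, distinct cuts give distinct rings. We use the same symbols for the corresponding rings in normalized extensions of $F$.

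\medskip\noindent
A \textbf{net} along $B$ is a family $z=(z_\mu)_{\mu\in B}$ with $z_{\mu'}-z_\mu\in\cO_\mu$ for $\mu\leq\mu'$. A \textbf{limit} of $z$ is an element $b$ with $b-z_\mu\in\cO_\mu$ for all $\mu$, and $z$ \textbf{converges in} a set if it has a limit there. The limits of $z$ depend only on the terms indexed by a cofinal subset of $B$, and only on $z_\mu$ modulo $\cO_\mu$.

\medskip\noindent
Operators in $\cO_B[\delta]$ send nets to nets and limits to limits. Call an operator $A$ \textbf{negligible} if its coefficients lie in $\fm_B$. They then lie in a single $\fm_\mu$, so $A(\cO_\mu)\subseteq\cO$. Hence for any net $z$:
\begin{equation}\label{negl}
\text{if $A$ is negligible, then $A(z_\mu)$ is a limit of the net $A(z)$ for all large $\mu\in B$.}
\end{equation}
A tuple $L=(L_1,\ldots,L_r)$ from $(F\cap\cO_B)[\delta]$ is \textbf{reduced} at $B$ if no nontrivial $C_F$-linear combination of the $L_i$ is negligible. We write $L(w):=\sum_iL_i(w_i)$ for $r$-tuples $w$. Let $S_L$ be the $C_F$-span of the coefficients of the $L_i$. As $S_L$ is finite-dimensional, there is $\mu_0\in B$ with $S_L\cap\fm_B\subseteq\fm_{\mu_0}$. We call such a $\mu_0$ a \textbf{threshold} for $L$.

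\begin{lemma}[No Cancellation]\label{nocancel}
Let $L$ be reduced at $B$, with threshold $\mu_0$. Let $w\in(V\cap\cO_{\mu_0})^r$ and $\mu\in B$. If $L(w)\in\cO_\mu$, then $w\in\cO_\mu^r$.
\end{lemma}
\begin{proof}
Suppose $\beta:=\min_ivw_i<\mu$. Then $\mu_0\leq\beta<\beta^+\leq\mu$. Let $u$ be a $w_i$ of value $\beta$, and take $c_i\in C_F$ with $w_i-c_iu\prec u$. By~\eqref{level} we have $w_i-c_iu\in\cO_{\beta^+}$ and $u\notin\cO_{\beta^+}$. So $L(w)\equiv A(u)$ modulo $\cO_{\beta^+}$, where $A:=\sum c_iL_i=\sum a_k\delta^k$ is not negligible.

Put $g:=u^\dagger$. Then $vg=\beta^+$ and $v(g^\dagger)=\beta^{++}\in B$. So $g$ is a unit of $\cO_{\beta^+}$, $g\notin\cO_B$, and $g^\dagger\prec g$. The last relation gives $\delta^ku\sim ug^k$, by induction on $k$. Let $d$ be maximal with $a_d\notin\fm_B$. Then $a_dg^d$ is a unit of $\cO_{\beta^+}$. For $k<d$ we have $a_kg^k\prec a_dg^d$, since $a_k/a_d\in\cO_B$. For $k>d$ we have $a_k\in\fm_{\mu_0}$, so $a_kg^k\in\fm_{\beta^+}$. Therefore $A(u)\sim a_dg^du\notin\cO_{\beta^+}$, and so $L(w)\notin\cO_\mu$.
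\end{proof}

\begin{definition}
We say that $V$ is \textbf{rigid} in $F$ if for every cut $B$, every $L$ reduced at $B$, and every net $z$ in $V^r$ along $B$,
\[
L(z)\text{ converges in }F\ \Longrightarrow\ z\text{ converges in }V^r.
\]
An admissible $H$-field $E$ is \textbf{rigid} if $V_E$ is rigid in $\widehat E$.
\end{definition}

\noindent
Subtracting $z_{\mu_0}$ from a net and replacing the earlier terms by $0$, we can always arrange that the net lies in $\cO_{\mu_0}^r$.

\begin{lemma}\label{firstorder}
Among admissible $H$-fields, rigidity is expressed by a computable set of sentences.
\end{lemma}
\begin{proof}
Let $F=\widehat E$ and $V=V_E$. Given $L\in F[\delta]^r$, $b\in F$ and $\mu_0\in\Psi_F^<$, put
\[
X:=(V\cap\cO_{\mu_0})^r,\qquad S:=\{\mu\in\Psi_F^<:\ b\in L(X)+\cO_\mu\}.
\]
We claim that rigidity is equivalent to the following condition on all $L,b,\mu_0$:
\begin{itemize}
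\item[(R)] if $S$ is a cut and $L$ is reduced at $S$ with threshold $\mu_0$, then $b\in L(X)+\cO_S$.
\end{itemize}
Assume rigidity and the hypothesis of (R). For $\mu\in S$ choose $z_\mu\in X$ with $b-L(z_\mu)\in\cO_\mu$. These form a net by Lemma~\ref{nocancel}. It has a limit $w\in V^r$, and then $w\in X$ and $b-L(w)\in\cO_S$.

Conversely, assume (R). Let $L$ be reduced at $B$ with threshold $\mu_0$, let $z$ be a net in $X$ along $B$, and let $b\in F$ be a limit of $L(z)$. Then $B\subseteq S$. There is $w\in X$ with $b-L(w)\in\cO_B$: use (R) if $S=B$, and any $\mu\in S\setminus B$ otherwise. By Lemma~\ref{nocancel}, $w$ is a limit of $z$. This proves the claim.

Now write $b$ and the coefficients of $L$ as differential rational functions of $y$ over $E$. Fix a bound on $r$ and on all orders and degrees. Then the data in (R), as well as the elements of $\Psi_F^<$, $V$ and $C_F=C_E$, are coded by tuples from $E$ of bounded length. So (R) is obtained from quantifier-free conditions $\varphi(y,a)$ by Boolean operations and quantification over tuples $a$ from $E$. By Fact~\ref{adh}(6) and compactness, $\varphi(y,a)$ holds iff
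\[
E\models\exists g>\cO\ \forall h\ \big(\cO<h<g\rightarrow\varphi(h,a)\big).
\]
This effectively yields one sentence for each bound.
\end{proof}

\begin{prop}\label{standard}
The $H$-fields $\Tlog$ and $E_0$ are rigid.
\end{prop}
\begin{proof}
Let $E$ be either field. We realize $\widehat E$ by series, in the manner of~\cite{DHK}. Let $\mathfrak N$ be the group of formal products $\fn=y^k\prod_n\ell_n^{q_n}$, with $k\in\Z$ and $(q_n)$ any real sequence, ordered lexicographically by $(q_0,q_1,\ldots;k)$. Put
\[
\gamma_n:=(\ell_0\cdots\ell_n)^{-1},\qquad\gamma:=\prod_n\ell_n^{-1},\qquad\partial\fn:=\Big(\sum_nq_n\gamma_n+k\gamma\Big)\fn.
\]
The set $\{\gamma_0,\gamma_1,\ldots,\gamma\}$ is reverse well-ordered, so $\partial$ extends termwise to $\R[[\mathfrak N]]$. The quotients $\gamma_{n'}/\gamma_n$ for $n'>n$, and $\gamma/\gamma_n$, involve only $\ell_{n+1},\ell_{n+2},\ldots$. Hence $\fn_1\succ\fn_2$ implies $\partial\fn_1\succ\partial\fn_2$ for $\fn_1,\fn_2\neq1$. So $\R[[\mathfrak N]]$ is an $H$-field extension of $E$, and $y$ is as in Fact~\ref{adh}(6), with $\partial y=\gamma y$.

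From now on we use $\delta=\gamma^{-1}\partial$. With $u_n:=\gamma_n/\gamma=\prod_{k>n}\ell_k$ we have
\[
\ell_n^\dagger=u_n,\qquad u_n^\dagger=\sum_{k>n}u_k,\qquad\gamma^\dagger=-\sum_nu_n.
\]
So $\R[[\mathfrak N]]$ is normalized, and the only cut is $B=\{vu_n:n\in\N\}$. Modulo $\cO$, the space $V_E$ consists of the series $\sum t_nu_n$ with $(t_n)$ an eventually constant sequence in $C_E$. These series lie in the differential ring $R$ generated by $E$, $y^{\pm1}$ and $\gamma^{\pm1}$. The fraction field of $R$ is $\widehat E$, and $v(R^\times)=\Gamma_{\widehat E}$.

\emph{Claim: if $b\in R$, then only finitely many powers of $y$ occur in $b$, and for fixed $k\in\Z$ and $d\in\N$ the coefficient of $y^ku_nu_{n+1}^d$ in $b$ is eventually constant in $n$.}

Let $\T_m:=\R[[\ell_0^\R\cdots\ell_m^\R]]$. Let $R_m$ be the $\T_m[y^{\pm1},u_m^{\pm1}]$-module spanned by the quasi-symmetric series
\[
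Q_e\ :=\ \sum_{m<n_1<\cdots<n_l}u_{n_1}^{e_1}\cdots u_{n_l}^{e_l}\qquad(l\geq0,\ e_1,\ldots,e_l\geq1).
\]
Products and derivatives of such series are $\Z$-linear combinations of such series. Also $\delta\T_m\subseteq u_m\T_m$ and $\delta u_m=u_mQ_{(1)}$. So $R_m$ is a differential ring. It contains $\gamma^{\pm1}=(\gamma_m/u_m)^{\pm1}$, and hence $b\in R_m$ for some $m$. The monomials $y,u_m,u_{m+1},\ldots$ are multiplicatively independent over the monomials of $\T_m$. Thus for $n>m$ and $a\in\T_m$, the coefficient of $y^ku_nu_{n+1}^d$ in $ay^{k'}u_m^hQ_e$ is the constant term of $a$ if $k'=k$, $h=0$ and $e=(1,d)$, and it is zero otherwise. (For $d=0$, read $e=(1)$.) The claim follows.

Now let $L$ be reduced at $B$, let $z$ be a net in $V_E^r$, and let $b\in\widehat E$ be a limit of $L(z)$. We may assume that $z$ lies in $R^r$. After multiplying by a common denominator $\asymp1$, we have $b\in R$ and $L_i\in R[\delta]$. By the claim, an element of $R\cap\cO_B$ is congruent modulo $\fm_B$ to a Laurent polynomial in $y$. Its coefficients lie in $C_E$, as we see by successively removing leading terms in the $H$-field $\widehat E$. By~\eqref{negl} we may therefore assume, changing $b$ within $R$, that
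\[
L_i=\sum_{k,d}c_{ikd}\,y^k\delta^d\qquad(c_{ikd}\in C_E).
\]
In $\R[[\mathfrak N]]$, the $i$th component of $z$ has a limit $Z_i=\sum_nt_{in}u_n$ with $t_{in}\in C_E$, and $b-L(Z)\in\cO_B$. Every monomial of $\delta^du_n$ is $u_n$ times a product of $d$ later $u$'s, and its leading term is $u_nu_{n+1}^d$. So the coefficient of $y^ku_nu_{n+1}^d$ in $L(Z)$ is $\sum_ic_{ikd}t_{in}$. This monomial is not in $\cO_B$, so it has the same coefficient in $b$. Thus $\sum_ic_{ikd}t_{in}$ is eventually constant in $n$, for all $k,d$. Since $L$ is reduced, the matrix $(c_{ikd})$, with rows indexed by $i$, has rank $r$. So each sequence $(t_{in})_n$ is eventually constant, and $Z\in V_E^r$.
\end{proof}

\section{Embedding Lemmas}

\noindent
The three steps in the proof of Theorem~\ref{qe} have to be lifted to fields. The first lemma shows that rigidity survives the lifts of Steps 1 and 2. Its elements $y_\beta$ are a field version of the copies of $\Z$ adjoined in~\cite[4.11, 4.12]{Geh}.

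\begin{lemma}[Adjoining constants and copies of $\Z$]\label{preserve}
Let $F_0\subseteq F$ be normalized $H$-fields with constant fields $C_0\subseteq C$. Suppose $N:=\Psi_F\setminus\Psi_{F_0}$ consists of negative elements, is closed under $\beta\mapsto\beta^+$, and
\[
F=F_0(C)(y_\beta:\beta\in N),\qquad vy_\beta=\beta,\qquad y_\beta^\dagger=y_{\beta^+}.
\]
If $V_0$ is rigid in $F_0$, then $V:=CV_0+\sum_{\beta\in N}Cy_\beta$ is rigid in $F$. (Here $CV_0$ is the $C$-span of $V_0$.)
\end{lemma}
\begin{proof}
Let $D$ be a $C_0$-basis of $C$, let $\mathfrak U$ be the group generated by the $y_\beta$, and let $R:=F_0[C][\mathfrak U]$, a differential ring. The $\psi(vy_\beta)=\beta^+$ are distinct and lie outside $\Psi_{F_0}$. So the $vy_\beta$ are $\Z$-linearly independent over $\Gamma_{F_0}$. For $\fu\neq1$ in $\mathfrak U$, let $\ord\fu$ be the least $\beta$ such that $y_\beta$ occurs in $\fu$; then $\psi(v\fu)=(\ord\fu)^+$. Since $C_0$ and $C$ lift the residue fields of $F_0$ and $F$,
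\begin{equation}\label{gauss}
v\Big(\sum_{d\in D,\ \fu\in\mathfrak U}a_{d\fu}\,d\fu\Big)\ =\ \min_{d,\fu}v(a_{d\fu}\fu)\qquad(a_{d\fu}\in F_0).
\end{equation}
So an element of $R$ lies in $\cO_\mu$ iff each of its terms does. It also follows that $v(R^\times)=\Gamma_F$, and that $vw\in\Psi_F$ for all $w\in V$ with $w\succ1$.

Let $L$ be reduced at a cut $B$, let $z$ be a net in $V^r$, and let $b\in F$ be a limit of $L(z)$. Clearing denominators, we arrange $b\in R$ and $L_i\in R[\delta]$. Call $\fu$ \emph{flat} if it involves no $y_\beta$ with $\beta\in B$. Flat monomials are units of $\cO_B$. If $\fu$ is not flat and $a\in F_0^\times$, then $\psi(v(a\fu))\leq(\ord\fu)^+\in B$, so $a\fu$ is not a unit of $\cO_B$. By~\eqref{negl} we may thus assume that only flat monomials occur in the coefficients of $L$.

Write $z=z^0+z^1$, with $z^0$ in $(CV_0)^r$ and $z^1$ in $(\sum Cy_\beta)^r$. Both are nets by~\eqref{gauss}. We may drop from $z^1$ the terms with $\beta\notin B$, as they lie in $\cO_B$. All monomials in $L(z^0_\mu)$ are flat, whereas for $\beta\in B\cap N$ all monomials in $L_i(y_\beta)$ have order $\beta$. We show that $z^1$ and $z^0$ converge in $V^r$.

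\emph{The net $z^1$.} For $\beta\in B\cap N$, the coefficient vector $c_\beta\in C^r$ of $y_\beta$ in $z^1_\mu$ is the same for all $\mu>\beta$. Take a threshold $\mu_1$ for $L$ that exceeds the orders of all nonflat monomials in $b$. If $\beta\geq\mu_1$ and $\mu=\beta^+$, then the part of order $\beta$ of $b-L(z_\mu)$ is $-L(c_\beta y_\beta)$, so $L(c_\beta y_\beta)\in\cO_{\beta^+}$. Lemma~\ref{nocancel} gives $c_\beta=0$. Hence the finite sum $\sum_{\beta<\mu_1}c_\beta y_\beta$ is a limit of $z^1$.

\emph{The net $z^0$.} The flat part of $b$ is a limit of $L(z^0)$. If $B_0:=B\cap\Psi_{F_0}$ is not cofinal in $B$, then $CV_0\cap\cO_\mu\subseteq\cO_B$ for large $\mu\in B$, and $z^0$ converges. So assume $B_0$ is cofinal in $B$. It is then a cut of $F_0$, and we index by $B_0$.

Write $L_i=\sum d\fu L_{id\fu}$ with $L_{id\fu}\in(F_0\cap\cO_B)[\delta]$. Choose $A=(A_1,\ldots,A_q)$ among the $L_{id\fu}$, forming a $C_0$-basis of their span modulo negligible operators. Then $A$ is reduced at $B_0$ in $F_0$. By~\eqref{negl} we may assume
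\[
L_i=\sum_{l,\fu}c_{il\fu}\,\fu A_l\qquad(c_{il\fu}\in C),
\]
where $\fu$ ranges over a finite set of flat monomials. We also arrange that $z^0$ lies in $\cO_{\mu_0}^r$ for a threshold $\mu_0$ of $A$. Let $\sum b_{d\fu}d\fu\in R$ be a limit of $L(z^0)$ that involves only flat monomials. Put
\[
w_{\fu}\ :=\ \Big(\sum_ic_{il\fu}z^0_i\Big)_{l\leq q}\ =\ \sum_{d\in D}d\,w_{d\fu},
\]
so that each $w_{d\fu}$ is a net in $(V_0\cap\cO_{\mu_0})^q$. By~\eqref{gauss}, $b_{d\fu}$ is a limit of $A(w_{d\fu})$. So $w_{d\fu}$ converges in $V_0^q$, by rigidity. For all but finitely many $d$ we have $b_{d\fu}=0$, and then $0$ is a limit of $w_{d\fu}$ by Lemma~\ref{nocancel}. Hence each $w_\fu$ converges in $(CV_0)^q$. As $L$ is reduced, the $C$-linear map $z^0\mapsto(w_\fu)_\fu$ is given by a matrix with a left inverse. So $z^0$ converges in $(CV_0)^r$.
\end{proof}

\medskip\noindent
The next lemma involves no derivation. Its point is that the errors range over \emph{rings}, so a product of two errors is no worse than one of them.

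\begin{lemma}[Linearization]\label{linearization}
Let $K$ be a real closed field with a convex valuation ring $\cO$, let $F$ be a subfield, and let $X\in K^n$. For each $i$, let $\mathcal C_i$ be a nonempty family of convex subrings containing $\cO$, with intersection $J_i$, such that $X_i\in F+A$ for all $A\in\mathcal C_i$. Suppose that
\begin{equation}\label{indep}
\sum_ip_iX_i\ \notin\ F+\sum_ip_iJ_i\qquad\text{for all nonzero }(p_1,\ldots,p_n)\in F^n.
\end{equation}
Then for each nonzero $P\in F[x_1,\ldots,x_n]$ there are $A_i\in\mathcal C_i$ such that $P(x)\sim P(X)$ for all $x\in\prod_i(X_i+A_i)$. In particular $P(X)\neq0$.
\end{lemma}
\begin{proof}
We use induction on the degree of $P$, the constant case being trivial. Let $P_i$ and $P_{ik}$ be the first and second partial derivatives of $P$. By induction there is a box $\mathcal B=\prod(X_i+A_i)$ on which each of them is either zero or $\sim$ its value at $X$. Fix $a\in\mathcal B\cap F^n$, and put $p_i:=P_i(a)$, $p_{ik}:=P_{ik}(a)$ and $J:=\sum p_iJ_i$. Not all $p_i$ are zero.

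The mean value theorem, applied to $P_i$ in the $k$th coordinate, gives $p_{ik}A_k\subseteq p_i\cO$. Likewise $p_{ik}A_i\subseteq p_k\cO$. Since $A_iA_k$ is the larger of the two rings, we get $p_{ik}A_iA_k\subseteq J$. Taylor's formula with Lagrange remainder now gives
\[
P(X)\ \in\ P(a)+\sum_ip_i(X_i-a_i)+J.
\]
By~\eqref{indep}, $P(X)\notin J$. So we can shrink each $A_i$ within $\mathcal C_i$ to get $P(X)\notin p_iA_i$. For $x$ in the smaller box, the mean value theorem gives $P(x)-P(X)\in\sum p_iA_i$, and hence $P(x)-P(X)\prec P(X)$.
\end{proof}

\begin{cor}[Adjoining limits]\label{limits}
Let $F\subseteq K$ be normalized $H$-fields with $K$ real closed, and let $V$ be rigid in $F$. For $i=1,\ldots,n$, let $z_i$ be a net in $V$ along a cut $B_i$ of $F$, with a limit $Z_i\in K$. Suppose that, for each cut $B$, no nontrivial $C_F$-linear combination of the $z_i$ with $B_i=B$ converges in $V$. Then for each nonzero differential polynomial $P$ over $F$,
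\[
P(Z_1,\ldots,Z_n)\ \sim\ P(z_{1,\mu_1},\ldots,z_{n,\mu_n})\qquad\text{for all sufficiently large }\mu_i\in B_i.
\]
\end{cor}
\begin{proof}
We apply Lemma~\ref{linearization} to finitely many of the elements $\delta^kZ_i$, with the families $\{\cO_\mu:\mu\in B_i\}$. Since $\delta^k(Z_i-z_{i,\mu})\in\cO_\mu$, only~\eqref{indep} needs proof. Suppose
\[
\sum p_{ik}\delta^kZ_i\in F+J,\qquad J:=\sum p_{ik}\cO_{B_i},
\]
with the $p_{ik}\in F$ not all zero. The $\cO$-submodules of $K$ form a chain. So after scaling we have $J=\cO_B$ for a cut $B$, and $p_{ik}=1$ for some $i,k$ with $B_i=B$.

If $p_{ik}\cO_{B_i}\neq J$, then $p_{ik}\cO_\mu\subseteq J$ for some $\mu\in B_i$. The corresponding term lies in $F+J$, and we discard it. If $p_{ik}\cO_{B_i}=\cO_B$, then each of the rings $\cO_{B_i},\cO_B$ is a module over the other. So $B_i=B$, and $p_{ik}$ is a unit of $\cO_B$. We are left with
\[
\sum_{B_i=B}A_i(Z_i)\ \in\ F+\cO_B,
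\]
where the operators $A_i\in(F\cap\cO_B)[\delta]$ are not all negligible. Renumber so that $(A_1,\ldots,A_r)$ is a maximal reduced subtuple; then $r\geq1$. Modulo negligible operators, each remaining $A_i$ equals $\sum_{l\leq r}c_{il}A_l$ with $c_{il}\in C_F$. By~\eqref{negl}, the net $\sum_{l\leq r}A_l(z_l+\sum_{i>r}c_{il}z_i)$ converges in $F$. By rigidity, $z_1+\sum_{i>r}c_{i1}z_i$ converges in $V$. This contradicts the hypothesis.
\end{proof}

\medskip\noindent
The last lemma follows the pattern of~\cite[Section 16.2]{ADH}.

\begin{lemma}[Adjoining monomials and pseudolimits]\label{final}
Let $M,M^*$ be real closed, $\omega$-free, newtonian $H$-fields, with $M^*$ being $|M|^+$-saturated. Let $F$ be an $H$-subfield of $M$ with $C_F=C_M$ and $\Psi_F$ cofinal in $\Psi_M$, and let $\iota:F\to M^*$ be an embedding. Suppose $\Gamma_M$ is spanned over $\Q$ by $\Gamma_F$ together with the values of the elements $f>0$ of $M$ such that
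\begin{equation}\label{good}
f^\dagger\in F\quad\text{and}\quad\iota(f^\dagger)\in(M^*)^\dagger.
\end{equation}
Then $\iota$ extends to an embedding $M\to M^*$.
\end{lemma}
\begin{proof}
The hypotheses persist when we extend $\iota$ to a larger $H$-subfield. So by Zorn's lemma we may assume that $\iota$ has no proper extension. Then $F$ is real closed. It is $\omega$-free by Fact~\ref{adh}(1), and hence newtonian by Fact~\ref{adh}(2).

Suppose $f>0$ satisfies~\eqref{good} and $vf\notin\Gamma_F$. Take $f^*>0$ in $M^*$ with $(f^*)^\dagger=\iota(f^\dagger)$. For $a\in F^\times$ and nonzero $k\in\Z$, put $g:=af^k$ and $g^*:=\iota(a)(f^*)^k$. Then $g\not\asymp1$, so $v(g^\dagger)$ is below some element of $\Psi_F$. As $(g^*)^\dagger=\iota(g^\dagger)$, it follows that $g^*\not\asymp1$. Therefore
\[
g\succ1\ \Longleftrightarrow\ g^\dagger>0\ \Longleftrightarrow\ g^*\succ1.
\]
So each nonzero polynomial over $F$ has a single dominant term at $f$, and the corresponding term dominates at $f^*$. Thus $f\mapsto f^*$ extends $\iota$ to $F(f)$, a contradiction.

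Hence $\Gamma_F=\Gamma_M$, and $M$ is an immediate extension of $F$. Any $f\in M\setminus F$ is a pseudolimit of a divergent pc-sequence in $F$. The image of this sequence has a pseudolimit in $M^*$ by saturation, and Fact~\ref{adh}(4) extends $\iota$ to $F\langle f\rangle$. So $F=M$.
\end{proof}

\section{The Theory $\Tdf$}

\noindent
Let $\Tdf$ be the theory of real closed, newtonian, rigid, admissible $H$-fields, in the language of Theorem~\ref{mainA}. It has a computable axiomatization by Lemma~\ref{firstorder}. By Fact~\ref{adh}(7), Example~\ref{ex} and Proposition~\ref{standard}, we have $\Tlog\models\Tdf$.

\begin{thm}[Lifting Theorem]\label{lifting}
Let $K,K^*\models\Tdf$, with $K^*$ being $(2^{|K|})^+$-saturated. Let $E$ be a rigid admissible $H$-subfield of $K$, and $\iota:E\to K^*$ an embedding. Let $j:(C_K,\Gamma_K)\to(C_{K^*},\Gamma_{K^*})$ be an embedding of scalar couples extending the one induced by $\iota$. Then $\iota$ extends to an embedding $K\to K^*$ that induces $j$.
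\end{thm}
\begin{proof}
We embed a larger field $H\supseteq K$ whose $\Psi$-set has a maximum. Take an elementary extension $K_1$ of $K$, of the same cardinality, with an element $y>0$ such that $\Gamma_K^<<vy<0$. Using this $y$, we view $\widehat E\subseteq\widehat K$ as subfields of $K_1$. Take an $\aleph_1$-saturated elementary extension
\[
(K',H,W)\ \succcurlyeq\ \big(K_1,\ \widehat K,\ V_K+(\widehat K\cap\fm)\big)
\]
of cardinality at most $2^{|K|}$. By Theorem~\ref{qe}, extend $j$ to the scalar couple of $K'$. Pick $y^*>0$ in $K^*$ with $vy^*=j(vy)$. By Fact~\ref{adh}(6), $y\mapsto y^*$ extends $\iota$ to $F_0:=\widehat E$, and this extension agrees with $j$ on values.

From now on, $K'$ carries the derivation $\gamma^{-1}\partial$ and $K^*$ the derivation $\iota(\gamma)^{-1}\partial$, where $\gamma=\partial y/y$. Both fields are normalized, and $j$ still commutes with $\psi$. An extension of $\iota$ respects the new derivations iff it respects the old ones. Put $C:=C_H$. Lemma~\ref{hat} and elementarity give:
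\begin{itemize}
\item $H$ is normalized, $\max\Psi_H=0$, and $\Psi_H^<$ is closed under successor and predecessor in $\Psi_{K'}$;
\item $W$ is a $C$-subspace of $H\cap(K')^\dagger$ that contains $H^\dagger$, $H\cap\fm$ and $V_E$, and $v(W\setminus\fm)=\Psi_H$.
\end{itemize}

\textbf{Step 1: constants and copies of $\Z$.} The set $\Psi_{F_0}^<$ is also closed under successor and predecessor, and it contains $\min\Psi_H$. So $N:=\Psi_H\setminus\Psi_{F_0}$ is a disjoint union of copies of $\Z$. If $u>0$ and $vu=\beta\in N$, then $u^\dagger>0$ and $v(u^\dagger)=\beta^+$. Starting arbitrarily far down in each copy of $\Z$ and using saturation, we find $y_\beta>0$ in $H$ and $y_\beta^*>0$ in $K^*$, for $\beta\in N$, such that
\[
vy_\beta=\beta,\quad y_\beta^\dagger=y_{\beta^+},\qquad vy_\beta^*=j\beta,\quad(y_\beta^*)^\dagger=y^*_{\beta^+}.
\]
Put $F_1:=F_0(C)(y_\beta:\beta\in N)$ and $V_1:=CV_E+\sum Cy_\beta\subseteq W$. Then $\Psi_{F_1}=\Psi_H=v(V_1\setminus\fm)$. By Lemma~\ref{preserve}, $V_1$ is rigid in $F_1$.

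Formula~\eqref{gauss} holds both in $H$ and in $K^*$. It shows that each nonzero element of $F_0[C][\mathfrak U]$ is $\sim ac\fu$ with $a\in F_0$, $c\in C$, $\fu\in\mathfrak U$, and the same computation applies in $K^*$. Hence $c\mapsto jc$ and $y_\beta\mapsto y_\beta^*$ extend $\iota$ to an embedding of $F_1$ that agrees with $j$ on constants and values. The space $V_1$ is spanned over $C$ by $\gamma^{-1}I(E)$ and by elements of $F_1^\dagger$. So for all $z\in V_1$,
\begin{equation}\label{compat}
\iota z\in(K^*)^\dagger\quad\text{and}\quad\nu(\iota z)=j(\nu z).
\end{equation}

\textbf{Step 2: the remaining logarithmic derivatives.} Let $U$ be a $C$-linear complement of $V_1+(H\cap\fm)$ in $W$, and put $V_2:=V_1\oplus U$. The map $\nu:(K^*)^\dagger\to\Gamma_{K^*}$ is linear and surjective. So, choosing values on a basis of $U$, we can extend $\iota|V_1$ to a semilinear map on $V_2$ that satisfies~\eqref{compat}. By~\eqref{nu} we then have $v(\iota z)=j(vz)$ for all $z\in V_2\setminus\fm$. We claim that this map and $\iota|F_1$ extend to an embedding of $F_2:=F_1\langle U\rangle$.

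Let $Z\in U$ be nonzero, and put
\[
B(Z):=\{\mu\in\Psi_H^<:\ Z\in V_1+\cO_\mu\}.
\]
Since $C\subseteq V_1$, we have $Z\notin V_1+\cO$. So for $a\in V_1$ we have $v(Z-a)\in\Psi_H^<$, and $Z-a$ is $\sim$ an element of $V_1$. It follows that $B(Z)$ is a cut of $F_1$, and that for any cut $B$ we have $Z\in V_1+\cO_B$ iff $B(Z)\supsetneq B$. Choose a net $z$ in $V_1$ along $B(Z)$ with limit $Z$. Then $v(\iota Z-\iota z_\mu)=jv(Z-z_\mu)\geq j\mu$, so $\iota Z$ is a limit of $\iota z$.

Let $U_0\subseteq U$ be a finite-dimensional subspace. The subspaces $\{0\}\cup\{Z\in U_0\setminus\{0\}:B(Z)\supseteq B\}$ form a flag. Take a basis $Z_1,\ldots,Z_n$ of $U_0$ adapted to this flag, with nets $z_1,\ldots,z_n$ as above. A nontrivial combination $Z$ of the $Z_i$ with $B(Z_i)=B$ has $B(Z)=B$, so $Z\notin V_1+\cO_B$. Thus the nets $z_i$ satisfy the hypothesis of Corollary~\ref{limits}. That hypothesis concerns only $F_1$ and $V_1$, so the corollary applies in $K'$ and also in $K^*$. Hence for each nonzero differential polynomial $P$ over $F_1$ there is $a\in F_1^\times$ with
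\[
P(Z_1,\ldots,Z_n)\sim a,\qquad(\iota P)(\iota Z_1,\ldots,\iota Z_n)\sim\iota a.
\]
So $Z_i\mapsto\iota Z_i$ gives an embedding of $F_1\langle U_0\rangle$ that agrees with the semilinear map on $U_0$. These embeddings are compatible as $U_0$ varies, which proves the claim.

\textbf{Step 3: the rest of $H$.} Put $y_0:=y$ and take $y_1,y_2,\ldots$ in $K'$ with $y_{n+1}'=y_n^\dagger$. As in Fact~\ref{adh}(5), these generate $F:=(F_2)_\omega\subseteq H_\omega$, and $\iota$ extends to $F$. Let $M\subseteq K'$ be a newtonization of the real closure of $H_\omega$. Then $C_F=C=C_M$, the set $\Psi_F$ is cofinal in $\Psi_M$, and $\Gamma_M$ is spanned over $\Q$ by $\Gamma_F$ and $\Gamma_H$.

Let $f>0$ be in $H$. Then $f^\dagger=z+\epsilon$ with $z\in V_2$ and $\epsilon\in H\cap\fm=I(H)\subseteq I(M)$. By Fact~\ref{adh}(3) there is $g\sim f$ in $M$ with $g^\dagger=z$, and $g$ satisfies~\eqref{good} by~\eqref{compat}. So Lemma~\ref{final} extends $\iota$ to $M$, which contains $K$. Finally, $\iota$ agrees with $j$ on $C$, and
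\[
v(\iota f)\ =\ v(\iota g)\ =\ \nu(\iota z)\ =\ j(\nu z)\ =\ j(vf).
\]
So the restriction of $\iota$ to $K$ induces $j$.
\end{proof}

\begin{cor}\label{mc}
$\Tdf$ is model complete and complete. Hence it axiomatizes the theory of $\Tlog$, and this theory is decidable.
\end{cor}
\begin{proof}
Let $E\subseteq K$ be models, and let $K^*$ be a sufficiently saturated elementary extension of $E$. Theorem~\ref{qe} provides $j$, and Theorem~\ref{lifting} embeds $K$ into $K^*$ over $E$. This gives model completeness.

Next, $E_0$ embeds into every model $K$. Indeed, by Fact~\ref{adh}(3) take $x_n\in K$ with $x_0'=1$ and $x_{n+1}'=x_n^\dagger$. Since $0<s0=\min\Psi_K$, induction gives $x_n'>0$, $x_n'\notin I(K)$, $x_n>C_K$ and $\psi(vx_n)=s^{n+1}0$. So $x_n\succ x_{n+1}^k$ for all $k$, and $\ell_n^q\mapsto x_n^q$ defines an embedding. As $E_0$ is rigid and admissible, Theorems~\ref{qe} and~\ref{lifting} embed $K$ into an elementary extension of any other model. By model completeness, all models are elementarily equivalent.
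\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainB}]
Part (1) is contained in Corollary~\ref{scstable}. For (2), let $K^*$ be a sufficiently saturated elementary extension of $K$. Let $t,t'$ be tuples from the scalar couple of $K^*$ with the same type over $(C,\Gamma)$ in $\Lsc$. Take $K\preccurlyeq K_1\preccurlyeq K^*$ with $|K_1|=|K|$ and $t$ in the scalar couple of $K_1$. By saturation, this couple has an embedding $j$ into that of $K^*$, over $(C,\Gamma)$, with $jt=t'$. Theorem~\ref{lifting} lifts $j$ to an embedding $K_1\to K^*$ over $K$, which is elementary by Corollary~\ref{mc}. So $t$ and $t'$ have the same type over $K$ in $K^*$, and (2) follows by compactness. Part (3) follows from (2) and Corollary~\ref{scstable}.
\end{proof}

\section{NIP}

\noindent
We use the transfer method of Jahnke and Simon~\cite{JS}, which builds on~\cite{CH}. Their Theorem~2.3 does not apply verbatim, so we adapt its proof. \emph{In the next two statements we work in a monster model of a complete countable theory $T$, and $D$ is a $0$-definable stably embedded set whose induced structure has NIP.}

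\begin{fact}[{\cite[Lemma 2.2]{JS}}]\label{js}
Let $(a_i)_{i<\omega}$ be indiscernible, and let $d_{2i}$ be tuples from $D$. Suppose $(a_{2i}d_{2i})_i$ and $(a_{2i}a_{2i+1})_i$ are indiscernible over $c$. Then there are $a_i'$ and $d_{2i+1}$ such that $a'_{2i}=a_{2i}$, $\tp((a_i')_i/c)=\tp((a_i)_i/c)$, and $(a_i'd_i)_i$ is indiscernible.
\end{fact}

\begin{lemma}\label{transfer}
Suppose that for all countable models $M\preccurlyeq N$ with $D(M)=D(N)$ and every element $c$ of $N$, the type $\tp(c/M)$ is implied by instances of NIP formulas. Then $T$ has NIP.
\end{lemma}
\begin{proof}
Call a sequence $(a_i)_{i<\omega}$ of countable tuples \emph{alternating} for $c$ if it is indiscernible, $(a_{2i}a_{2i+1})_i$ is indiscernible over $c$, and $\tp(a_0/c)\neq\tp(a_1/c)$. If $T$ does not have NIP, there is such a sequence for a single element $c$.

An alternating sequence can be enlarged in two ways, while keeping the old $a_0$ and the type of the old sequence over $c$. First, we can lengthen the tuples so that $a_0$ enumerates a model. This uses only Ramsey's theorem, compactness and an automorphism over $c$. Second, we can append to $a_0$ any countable tuple $d$ from $D$. For this, choose $d_{2i}$ with $\tp(a_{2i}d_{2i}/c)=\tp(a_0d/c)$, and make $(a_{2i}d_{2i}a_{2i+1})_i$ indiscernible over $c$ by extraction. Then apply Fact~\ref{js}, extract again to make the pairs indiscernible over $c$, and move the first term back to $a_0d$ over $c$.

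Alternating these operations, we get chains of countable models $(M_n)$ and $(N_n)$ with $M_n\cup\{c\}\subseteq N_n$ and $D(N_n)\subseteq M_{n+1}$, where $M_n$ is enumerated by $a_0$ at stage $n$. By compactness there is an alternating sequence in which $a_0$ enumerates $M:=\bigcup M_n$. For $N:=\bigcup N_n$ we have $M\preccurlyeq N$, $c\in N$ and $D(M)=D(N)$.

If $\theta$ is an NIP formula and $\theta(c,a_0)$ holds, then $\theta(c,a_{2i})$ holds for all $i$. By finite alternation and indiscernibility of the pairs, $\theta(c,a_1)$ holds. Such formulas imply $\tp(c/M)$, and $a_0,a_1$ have the same type. Hence $\tp(a_0/c)=\tp(a_1/c)$, a contradiction.
\end{proof}

\noindent
The following completes the proof of Theorem~\ref{mainA}.

\begin{thm}
The scalar couple $(\R,\Gamma_{\log})$ and the field $\Tlog$ have NIP.
\end{thm}
\begin{proof}
For the scalar couple take $D=C\cup\Psi$. By Corollary~\ref{scstable}, $D$ is stably embedded and its induced structure has NIP. Let $M\preccurlyeq N$ have the same $C$ and $\Psi$, and let $\alpha\in\Gamma_N\setminus\Gamma_M$. By Step~3 of Theorem~\ref{qe} and quantifier elimination, $\tp(\alpha/M)$ is implied by formulas $\psi(x-\beta)\geq\tau$. These define convex sets, so they are NIP, and Lemma~\ref{transfer} applies.

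For the field, add the sort $\Gamma$ and take $D=C\cup\Gamma$. By Theorem~\ref{mainB}(2) and the previous paragraph, $D$ is stably embedded and its induced structure has NIP. Let $M\preccurlyeq N$ be an immediate extension, and let $c\in N\setminus M$. Suppose $c'$ satisfies all formulas $x-a\preceq b$ in $\tp(c/M)$. Then $c$ and $c'$ are pseudolimits of the same divergent pc-sequence in $M$. By Fact~\ref{adh}(4) and Lemma~\ref{final}, $c\mapsto c'$ extends to an embedding of $N$ over $M$. It is elementary by Corollary~\ref{mc}. So $\tp(c/M)$ is again implied by formulas defining convex sets, and Lemma~\ref{transfer} applies.
\end{proof}

\section{Final Remarks}

\noindent
By Corollary~\ref{mc}, every definable set in $\Tlog$ is existentially definable. We have eliminated quantifiers completely only for the constant field and the value group. The following questions are not settled here.

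\begin{enumerate}
\item Does the field $\Tlog$ have quantifier elimination in a natural language, as $\T$ does~\cite{ADH}? Theorem~\ref{lifting} suggests adding primitives that make substructures generate rigid admissible subfields.
\item Is rigidity independent of the other axioms of $\Tdf$? Can it be replaced by finitely many axioms?
\item Is the field $\Tlog$ distal, like its asymptotic couple~\cite{GK}?
\end{enumerate}

\end{document}
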